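# Exceptional objects on rational surfaces with nef anticanonical divisor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify exceptional objects up to spherical twists on every rational surface with nef anticanonical divisor, in any characteristic. Among rational surfaces with $K^2\ge0$, these are exactly the ones on which the classification holds.

## 1 Introduction

Let $X$ be a smooth projective surface over an algebraically closed field $k$, and put $D(X)=D^b(\operatorname{coh}X)$. An object $E\in D(X)$ is *exceptional* if $\operatorname{RHom}(E,E)=k$. By Kuleshov and Orlov [KO], an exceptional object on a del Pezzo surface is a shift of a vector bundle or of a line bundle on a $(-1)$-curve. A $(-2)$-curve destroys this description, because of the following autoequivalences.

**Definition 1.1** ([ST]). An object $S$ is *spherical* if $S\otimes\omega_X\cong S$ and $\operatorname{RHom}(S,S)=k\oplus k[-2]$. Its *twist* is the autoequivalence
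$$T_SA=\operatorname{Cone}(\operatorname{RHom}(S,A)\otimes S\to A).$$
We write $B(X)$ for the group generated by the $T_{\mathcal O_C(a)}$, where $C$ is a $(-2)$-curve and $a\in\mathbb Z$.

**Conjecture 1.2** ([OU, Conjecture 1.3], in the form of [IOU, Conjecture 1.3 (1)]). On a weak del Pezzo surface, every exceptional object is sent by an element of $B(X)$ to a shift of a vector bundle or of a line bundle on a $(-1)$-curve.

Okawa and Uehara [OU, Theorem 1.4] proved this for sheaves on $\mathbb F_2$. Cao and Jiang [CJ] treated torsion sheaves on weak del Pezzo surfaces of type A and degree at least three. Ishii, Okawa and Uehara [IOU] settled all objects on $\mathbb F_2$. We prove the conjecture, and we do not need $-K_X$ to be big.

**Theorem 1.3.** *Let $X$ be a rational surface with $-K_X$ nef, in any characteristic. For every exceptional object $E\in D(X)$ there is $\Phi\in B(X)$ such that $\Phi E$ is a shift of an exceptional vector bundle or of a line bundle on a $(-1)$-curve.*

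The case $K_X^2=0$ includes all relatively minimal rational elliptic and quasi-elliptic surfaces, with arbitrary singular or multiple fibers. It also includes the surfaces whose only anticanonical divisor is a configuration of $(-2)$-curves. In the range $K_X^2\ge0$ the hypothesis is optimal.

**Corollary 1.4.** *For a rational surface $X$ with $K_X^2\ge0$, the following are equivalent.*

1. *$-K_X$ is nef.*
2. *Every exceptional object is sent by some autoequivalence to a vector bundle or to a line bundle on a $(-1)$-curve.*
3. *$X$ has no smooth rational curve of self-intersection at most $-3$.*

We also determine the exceptional objects with a given class, a problem raised for $\mathbb F_2$ in [OU].

**Theorem 1.5.** *Let $X$ be as in Theorem 1.3. Two exceptional objects with the same class in $K_0(X)$ differ by an even shift and an element of $B(X)$ acting trivially on $K_0(X)$. If the class has positive rank, it contains a unique exceptional vector bundle.*

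**Theorem 1.6.** *Let $X$ be as in Theorem 1.3.*

1. *The exceptional collections of length $\operatorname{rank}K_0(X)$ form one orbit under mutations and shifts. In particular they are full.*
2. *Every exceptional object belongs to a full exceptional collection.*

**Remark 1.7.** Thus parts (1), (2) and (4) of [IOU, Conjecture 1.3] hold whenever $X$ is rational and $-K_X$ is nef. Part (3) asks that every exceptional collection extend to a full one, and we prove it only for a single object. We do not treat $K_X^2<0$.

We twist along simple subobjects of an extreme cohomology object. This idea is due to Hara and Wemyss [HW], and Bapat, Deopurkar and Licata [BDL] have a version that reduces the spread of phases. For a finite root system the procedure stops. Our root systems have a radical of rank one or two, so the main issue is termination. In rank one we pass to smaller affine root systems, as Shimpi [Sh] does in classifying torsion pairs. In rank two we minimize the spread of phases by linear programming.

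### Notations and Conventions

Except in the proof of Corollary 1.4, $X$ is rational and $-K=-K_X$ is nef. We put $\omega=\omega_X$ and $\operatorname{Hom}^i(A,B)=\operatorname{Hom}(A,B[i])$. An object $A$ is *rigid* if $\operatorname{Hom}^1(A,A)=0$, and $A\perp B$ means $\operatorname{RHom}(A,B)=0$.

Cohomology sheaves are written $\mathcal H^i$, and cohomology objects for other hearts are written $H^i$. For a closed subset $Z$, we denote by $D_Z$ the category of objects supported on $Z$, and by $\Gamma_ZA$ the largest subsheaf of $A$ supported on $Z$. The subgroup $B_Z\subset B(X)$ is generated by the twists along curves in $Z$. Its elements do not change an object outside $Z$. For objects of rank zero, $\chi(A,B)=-c_1(A)\cdot c_1(B)$.

## 2 Proof of Theorem 1.3

### 2.1 Preparations

Let $\Delta$ be the union of the $(-2)$-curves. By the Hodge index theorem, each connected component of $\Delta$ is either negative definite or *affine*, that is, of extended Dynkin type. An affine component carries a minimal positive cycle $F$ with $F^2=0$. In that case $K^2=0$ and $F\sim-mK$ for some $m>0$.

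A negative definite union $Z$ of $(-2)$-curves contracts to rational double points. Hence $\omega$ is trivial near the union of $Z$ and any finite set.

Fix $Y\in|-K|$, with equation $s\colon\omega\to\mathcal O_X$, of one of the following kinds.

* (I) $Y$ is integral and disjoint from $\Delta$.
* (II) $Y$ is the cycle $F$ of an affine component.

If $K^2>0$, a general member is of kind (I) by [BT, Proposition 2.12]. If $K^2=0$, any member will do. Indeed it is connected, has degree zero on each of its components, and has degree one on a $(-1)$-curve.

Part (1) below is Mukai's lemma; compare [Ku].

**Lemma 2.1.**

1. *Let $A\to E\to B$ be a triangle with $\operatorname{Hom}(A,B)=\operatorname{Hom}(A,B\otimes\omega)=0$. If $E$ is rigid, so are $A$ and $B$.*
2. *The support of a rigid torsion sheaf is a union of $(-1)$-curves and $(-2)$-curves.*
3. *A rigid object $T\in D_\Delta$ satisfies $T\otimes\omega\cong T$.*

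*Proof.* (1) In the spectral sequence of the filtered complex $\operatorname{RHom}(E,E)$, the term $\operatorname{Hom}^1(A,A)\oplus\operatorname{Hom}^1(B,B)$ receives a differential only from $\operatorname{Hom}(A,B)$ and sends one only to $\operatorname{Hom}^2(B,A)$. Both vanish.

(2) Fix an irreducible component of the support, and divide by the largest subsheaf supported on the other components. The quotient $A$ is rigid by (1), so $-c_1(A)^2=\chi(A,A)>0$.

(3) The object $T$ comes from a thickening $\Delta'$ of $\Delta$, and $\omega|_{\Delta'}$ lies in the smooth connected group $\operatorname{Pic}^0(\Delta')$ [BLR, 9.2]. Each $L$ in this group extends to the formal completion, and so acts on $D_\Delta$ by an autoequivalence. Thus every $T\otimes L$ is rigid. By cohomology and base change, a rigid member of a family is isomorphic to all nearby members. Connectedness gives the claim. ∎

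**Lemma 2.2.** *The cohomology sheaves of an exceptional object $E$ are rigid, and exactly one of them is not supported on $\Delta$.*

*Proof.* Put $H=\bigoplus\mathcal H^i(E)$. The spectral sequence from $\operatorname{Ext}^p(H,H)$ to $\operatorname{Hom}^*(E,E)$ has columns $p=0,1,2$. It gives
$$\operatorname{Ext}^1(H,H)=0,\qquad \dim\operatorname{Hom}(H,H)-\dim\operatorname{Hom}(H,H\otimes\omega)=1.$$
By Lemma 2.1, $\Gamma_YH$ is zero in case (I) and is invariant under $\otimes\omega$ in case (II).

Put $\bar H=H/\Gamma_YH$. For $i=0,1$, let $R_i$ be the image of $\operatorname{Hom}(H,H\otimes\omega^i)$ in $\operatorname{Hom}(H,\bar H\otimes\omega^i)$. Then $s$ embeds $R_1$ in $R_0$ with codimension one. The projections onto those summands $\mathcal H^i/\Gamma_Y\mathcal H^i$ whose support meets $Y$ are linearly independent modulo $sR_1$. So there is at most one such summand. The others are rigid, hence supported on $\Delta$. Finally $E\notin D_\Delta$, since $\chi(E,E)$ is odd. ∎

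We always shift $E$ so that the distinguished sheaf is $\mathcal H^0(E)$, and we put $r=\operatorname{rank}E\ge0$. By Serre duality, the derived restriction $W=E|_Y$ satisfies
$$\operatorname{RHom}_Y(W,W)=k\oplus k[-1].\tag{2.1}$$

We call $E$ *good along* a curve $Z$ if either $r>0$ and $E$ is a vector bundle near $Z$, or $r=0$ and $Z\not\subset\operatorname{Supp}E$.

In case (I), $E$ is always good along $Y$. For $r=0$ this is Lemma 2.1 (2). For $r>0$, the object $W$ is a sheaf, because $\Gamma_YH=0$. It has no subsheaf $\mathcal O_p$, since $W\to\mathcal O_p\to W$ would contradict (2.1). Being perfect, it is locally free.

Put $\mu=-K\cdot c_1/\operatorname{rank}$.

**Lemma 2.3.**

1. *If $K^2=0$ and $W$ is a simple vector bundle on $Y$, every nonzero map $W\to W\otimes\omega^i$ is an isomorphism.*
2. *Let $V,V'$ be vector bundles on $X$ with simple restrictions to $Y$ and with $\mu(V)\ge\mu(V')$. Then every nonzero map $V\to V'$ is injective.*

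*Proof.* Let $A$ be a nonzero proper subsheaf of a simple bundle $W$ on $Y$. Since $\omega_Y$ is trivial,
$$\chi_Y(W,A)=\dim\operatorname{Hom}(W,A)-\dim\operatorname{Hom}(A,W)<0=\chi_Y(W,W).$$
So $W$ is stable for the additive function $\chi_Y(W,-)$. When $K^2=0$ this function is unchanged by $\otimes\omega$, which gives (1). Taking for $A$ the restriction of a saturated subsheaf shows that $V$ and $V'$ are $\mu$-stable, which gives (2). ∎

**Lemma 2.4.** *Let $A$ be a simple torsion sheaf with $c_1(A)^2<0$ and support $Z$. Then some element of $B_Z$ sends $A$ to a line bundle on a $(-1)$-curve or a $(-2)$-curve. In particular, if $A$ is spherical then $T_A\in B_Z$.*

*Proof.* The sheaf $A$ is pure. Choose a curve $C\subset Z$ with $c_1(A)\cdot C<0$, and let $a$ be maximal with $\operatorname{Hom}(\mathcal O_C(a),A)\ne0$.

If $\operatorname{Hom}(A,\mathcal O_C(a))\ne0$, simplicity gives $A\cong\mathcal O_C(a)$. This always happens when $C^2=-1$, by Serre duality and $\chi(\mathcal O_C(a+1),A)>0$.

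Otherwise $C^2=-2$. The evaluation map $\operatorname{Hom}(\mathcal O_C(a),A)\otimes\mathcal O_C(a)\to A$ is injective, and $\operatorname{Ext}^2(\mathcal O_C(a),A)=0$. So $T_{\mathcal O_C(a)}A$ is a simple sheaf with the smaller cycle $c_1(A)+(c_1(A)\cdot C)C$. We conclude by induction. ∎

### 2.2 Twisting along simple objects

Let $\mathcal D$ be either $D_Z$ with $Z\subset\Delta$, or the category of objects with support of dimension at most one.

**Definition 2.5.** A *system* $(\mathcal A,\mathcal S)$ consists of the heart $\mathcal A$ of a bounded t-structure on $\mathcal D$ and a finite set $\mathcal S$ of simple objects of $\mathcal A$ supported on $\Delta$, both invariant under $\otimes\omega$. Write $\mathcal N$ for the extension closure of $\mathcal S$. We require that

* every object of $\mathcal A$ has a largest subobject in $\mathcal N$;
* the radical of $\chi$ on $K_0(\mathcal N)$ pairs to zero with all of $\mathcal D$.

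For $S\in\mathcal S$ and $A\in\mathcal A$, the space $\operatorname{Hom}^i(S,A)$ vanishes unless $0\le i\le2$. The form $\chi$ is even and positive semidefinite on $K_0(\mathcal N)$. Hence each $S\in\mathcal S$ is either spherical or *isotropic*, meaning $\chi(S,S)=0$.

It follows that $\mathcal S$ splits into mutually orthogonal *components*. Each is an orbit of isotropic objects under $\otimes\omega$, or a Dynkin or affine diagram of spherical objects. Let $B(\mathcal S)$ be the group generated by the twists along the spherical members.

**Lemma 2.6.** *Suppose that $\mathcal S$ has no Dynkin component. Then $A\in\mathcal A$ satisfies $A\perp\mathcal N$ if and only if $\operatorname{Hom}(A,\mathcal N)=0$. Such objects form a Serre subcategory.*

*Proof.* Assume $\operatorname{Hom}(A,\mathcal N)=0$, and let $A_0\subset A$ be the largest subobject in $\mathcal N$. Then $\chi(S,A/A_0)=-\dim\operatorname{Hom}^1(S,A/A_0)$ for all $S\in\mathcal S$. Some combination of the $S$ with all coefficients positive lies in the radical, so $A/A_0\perp\mathcal N$. Then $A_0$ is a direct summand of $A$, and hence zero.

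The Hom condition passes to quotients, and orthogonality passes to the third term of a triangle. This gives the last claim. ∎

For spherical $S\in\mathcal S$ and $A\in\mathcal A$, the defining triangles give
$$\begin{aligned}T_SA&\in\mathcal D^{[0,1]},& H^1(T_SA)&=\operatorname{Hom}(A,S)^\vee\otimes S,\\ T_S^{-1}A&\in\mathcal D^{[-1,0]},& H^{-1}(T_S^{-1}A)&=\operatorname{Hom}(S,A)\otimes S.\end{aligned}\tag{2.2}$$
They also give, for $G\in\mathcal D$ and $\Phi\in B(\mathcal S)$,
$$H^i(\Phi G)\cong H^i(G)\quad\text{in }\mathcal A/\mathcal N.\tag{2.3}$$
Let $M(G)$ be the largest subobject of $H^0(G)$ in $\mathcal N$. By (2.3),
$$\text{a simple subobject of }H^0(\Phi G)\text{ not in }\mathcal S\text{ embeds in }H^0(G)/M(G).\tag{2.4}$$

We call $G$ *tight* if the following hold for every $\Phi\in B(\mathcal S)$.

* (T1) If $\Phi G\in\mathcal D^{\ge0}$, then $M(\Phi G)\otimes\omega\cong M(\Phi G)$.
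* (T2) Take cohomology with respect to any $\omega$-invariant heart of $\mathcal D$ for which $H^{<0}(\Phi G)=0$. Let $M\subset H^0(\Phi G)$ be a subobject belonging to $\mathcal N$, and let $b\ge0$. Suppose that the $H^i(\Phi G)$ with $i>b$ lie in an $\omega$-invariant Serre subcategory orthogonal to $M$. Then $\operatorname{Hom}(H^b(\Phi G),M)=0$.

**Proposition 2.7.** *If $G\in\mathcal D^{[0,n]}$ is tight, there is $\Phi\in B(\mathcal S)$ with $\Phi G\in\mathcal D^{[0,n]}$ and $M(\Phi G)=0$.*

*Proof.* The components can be treated one after another, so assume there is only one. Say that $G$ has *type $b$* if $G\in\mathcal D^{\ge0}$ and $H^i(G)\perp\mathcal N$ for $i>b$. In the Dynkin case we require $H^i(G)=0$ for $i>b$. By (2.3) it suffices to prove the following.

**Claim.** *If $G$ is tight of type $b\ge0$, then some $\Phi G$ has type $b$ and $M(\Phi G)=0$.*

Put $M=M(G)$ and $N=H^b(G)$. By (T2) and Lemma 2.6,
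$$\operatorname{Hom}(N,M)=0.\tag{2.5}$$

*Step 1.* Suppose that a real linear form $\theta$ on $K_0(\mathcal N)$ is negative on every nonzero subobject of $M$, and on only finitely many positive roots. Here $\mathcal S$ is Dynkin or affine. We prove the Claim by induction on the number of these roots.

Let $S\subset M$ be simple. By (2.2) and (2.5), $T_SG$ has type $b$. Let $M'$ be a nonzero subobject of $M(T_SG)$. Since $\operatorname{Hom}(S,T_SG)=\operatorname{Hom}(S[1],G)=0$, the object $A=T_S^{-1}M'$ lies in $\mathcal N$. Applying (2.2) to the cone of $M'\to T_SG$ shows that the kernel of $A\to H^0(G)$ is a sum of copies of $S$. Hence $\theta(A)<0$.

Thus the reflection of $\theta$ in $[S]$ satisfies the hypothesis for $T_SG$, and it is negative on one positive root fewer. Taking $\theta=-\operatorname{length}$ settles the Dynkin case.

*Step 2.* Let $\mathcal S$ be an isotropic orbit, and suppose $M\ne0$. After lowering $b$, we may assume $N\not\perp\mathcal N$. By Lemma 2.6, $N$ has a quotient in $\mathcal S$. By (T1), every member of $\mathcal S$ embeds in $M$. This contradicts (2.5).

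From now on $\mathcal S$ is affine, with imaginary root $\delta$. We use induction on $|\mathcal S|$ and then on $b$. Let $\Lambda$ be the cone of real linear forms that vanish on $\delta$ and are nonpositive on all subobjects of $M$.

*Step 3: the case $\Lambda=0$.* There are subobjects $M_i\subset M$ whose classes span $K_0(\mathcal N)_{\mathbb R}$, with $\sum a_i[M_i]=\delta$ and all $a_i>0$.

Put $\Phi_0=\mathrm{id}$. As long as $H^b(\Phi_tG)$ has a quotient $S\in\mathcal S$, put $\Phi_{t+1}=T_S^{-1}\Phi_t$. Here $\operatorname{Hom}(S,\Phi_tG)=0$ by (2.5), so the type remains $b$. If the process stops, then $H^b(\Phi_tG)\perp\mathcal N$. For $b=0$ this gives $M(\Phi_tG)=0$, and for $b>0$ we use the induction on $b$.

We show inductively that $\Phi_t^{-1}\mathcal N\subset\mathcal D^{[0,1]}$ and $\Phi_tM_i\in\mathcal N$. The object $L_t=\Phi_t^{-1}S$ is simple in the tilt $\Phi_t^{-1}\mathcal N$ of $\mathcal N$, so it lies in $\mathcal N$ or in $\mathcal N[-1]$. Since $\operatorname{Hom}(G,L_t[-b])\ne0$, it lies in $\mathcal N$. Since $\operatorname{Hom}(L_t,G)=0$, we have $\operatorname{Hom}(S,\Phi_tM_i)=0$. Now (2.2) gives both assertions for $t+1$.

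For $u>t$ we have $\Phi_uL_t\in\mathcal D^{[-1,0]}$. Also $\Phi_uL_t\in\mathcal D^{\le-1}$, because $\Phi_{t+1}L_t=S[1]$. So $[\Phi_uL_t]$ is negative while $[\Phi_tL_t]$ is positive, and the $\Phi_t$ act on $K_0(\mathcal N)$ in distinct ways. But the relation $\sum a_i[\Phi_tM_i]=\delta$ among effective classes allows only finitely many actions. So the process stops.

*Step 4: the case $\Lambda\ne0$.* Choose a nonzero $\lambda\in\Lambda$ vanishing on as few classes of subobjects of $M$ as possible. Call a subobject *null* if $\lambda$ vanishes on it. Perturbing $\lambda$ shows the following.

> (†) A form that vanishes on $\delta$ and is nonpositive on all null subobjects of $M$ vanishes on all of them.

Call $A\in\mathcal N$ *semistable* if $\lambda(A)=0$ and $\lambda\le0$ on its subobjects. Let $\mathcal S'$ be the set of stable factors of the largest null subobject of $M$, and let $\mathcal N'$ be its extension closure. By (T1), $\mathcal S'$ is $\omega$-invariant. Each of its members is the quotient of one null subobject by another.

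The objects of $\mathcal N$ whose nonzero quotients all have $\lambda>0$ form a torsion class $\mathcal T$ in $\mathcal A$. Let $\mathcal A'\subset\mathcal D^{[0,1]}$ be the tilt containing $\mathcal T[-1]$. On the objects of $\mathcal A'$ with cohomology in $\mathcal N$ we have $\lambda\le0$, with equality exactly for the semistable objects of $\mathcal N$. Hence stable objects are simple in $\mathcal A'$, and $(\mathcal A',\mathcal S')$ is a system. It has three further properties.

* It has no Dynkin component. Such a component would span a class $v$ with $\chi(v,-)$ negative on its members and zero on the other members of $\mathcal S'$, against (†).
* Each affine component has fewer than $|\mathcal S|$ members, since their classes are linearly independent and lie in $\ker\lambda$.
* $B(\mathcal S')\subset B(\mathcal S)$. Indeed, a spherical $A\in\mathcal N\setminus\mathcal S$ has $\chi(S,A)>0$ for some $S\in\mathcal S$. One of $\operatorname{Hom}(S,A)$ and $\operatorname{Hom}(A,S)$ vanishes, so one of $T_S^{\pm1}A$ is a shorter object of $\mathcal N$.

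It follows that $G$ is tight for the new system. The truncation $G_1=\tau_{\le b}G$ has $\mathcal A'$-cohomology in degrees $[0,b]$, and the higher $H^i(G)$ lie in both hearts. We apply Step 2 and the induction hypothesis to the components of $\mathcal S'$. This gives $\Phi\in B(\mathcal S')$ such that $\Phi G_1$ has $\mathcal A'$-cohomology in degrees $[0,b]$ and $\operatorname{Hom}(\mathcal N',\Phi G)=0$.

In particular $\Phi G\in\mathcal D^{\ge0}$ and $\lambda\le0$ on the subobjects of $M(\Phi G)$. By (2.4) for $\mathcal A'$, none of these subobjects is stable, so $\lambda<0$ on all the nonzero ones. Step 1 then applies to $\theta=\lambda+\varepsilon\cdot\operatorname{length}$ with small $\varepsilon>0$, provided that $\Phi G$ has type $b$ for $\mathcal A$. So it remains to prove that $Q=H^{b+1}(\Phi G_1)\in\mathcal T$ vanishes.

We first show that the image $I$ of any map from $N$ to an object $A\in\mathcal N'$ lies in $\mathcal N'$. Divide $I$ and $A$ by the largest null subobject of $I$, so that $\operatorname{Hom}(\mathcal N',I)=0$. For a null $M'\subset M$, Serre duality and (2.5) give $\chi(I,M')=-\dim\operatorname{Hom}^1(I,M')$. By (†), $I\perp M'$ for all such $M'$. Hence $I\perp\mathcal N'$, and $I=0$.

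Let $\bar N$ be the quotient of $N$ by its torsion part in $\mathcal T$. It is the $b$-th $\mathcal A'$-cohomology of $G_1$. By (2.3), $Q[-1]$ is a quotient of $\bar N$ in $\mathcal A'/\mathcal N'$. As $Q[-1]$ has no nonzero subobject in $\mathcal N'$, the quotient map is represented by a morphism $N_0\to Q[-1]$, where $N_0$ is the kernel of an $\mathcal A'$-epimorphism $\bar N\to A\in\mathcal N'$.

The $\mathcal A$-cokernel of $\bar N\to A$ lies in $\mathcal T$, and also in $\mathcal N'$ by what we just proved. So it is zero, and $N_0\in\mathcal A$. Therefore $\operatorname{Hom}(N_0,Q[-1])=0$, and $Q=0$. ∎

### 2.3 Negative definite configurations

Let $Z\subset\Delta$ be a negative definite union of curves, with contraction $f\colon X\to X_0$. We use the hearts ${}^{-1}\mathrm{Per}(X/X_0)$ and ${}^0\mathrm{Per}(X/X_0)$ of [VdB, Section 3].

They are noetherian and agree with $\operatorname{coh}X$ outside $Z$. An object $A$ of either heart is an extension of the sheaf $\mathcal H^0(A)$ by the subobject $\mathcal H^{-1}(A)[1]$, which is supported on $Z$. The objects supported on $Z$ have finite length and include the points of $Z$. The simple ones are $\mathcal O_C(-1)[1]$ and $\mathcal O_{Z'}$ in the first heart, and $\mathcal O_C(-1)$ and $\omega_{Z'}[1]$ in the second. Here $C$ runs over the curves in $Z$, and $Z'$ over the fundamental cycles.

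Restricting to objects with support of dimension at most one gives two systems. The functor $(-)^\vee[2]$ exchanges their simple objects, and their twists lie in $B_Z$ by Lemma 2.4.

**Proposition 2.8.** *Let $E$ be exceptional, and put $U=X\setminus Z$.*

1. *If $Z\cap Y=\emptyset$ and $E|_U$ is a vector bundle, then $\Phi E$ is a vector bundle for some $\Phi\in B_Z$.*
2. *If $r=0$ and $E|_U$ is a sheaf, then $\Phi E$ is a sheaf for some $\Phi\in B_Z$.*

*Proof.* In case (2) put $G=E$. In case (1) put $G=E\otimes\mathcal O_\Gamma$, where $\Gamma$ is the pullback of an effective Cartier divisor through $f(Z)$. Both $G$ and $G^\vee[1]$ are sheaves on $U$.

We claim that no nonzero map $G\to G[i]$ with $i\le0$ factors through $D_Z$. This is clear in case (2). In case (1), extend $E|_U$ to a bundle $V$ on $X$. An endomorphism $g$ of $V|_U$ has constant characteristic polynomial, because $H^0(\mathcal O_U)=k$. For an eigenvalue $c$, the map $g-c$ extends to a non-injective map $V\to V(lZ)$ with $l\gg0$. It vanishes by Lemma 2.3, so $\operatorname{End}(E|_U)=k$.

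The local cohomology sequence now gives $H^{\le1}_Z(E^\vee\otimes E)=0$. Since $\mathcal O(\Gamma)$ is trivial near $Z$, we get $H^{\le0}_Z(G^\vee\otimes G)=0$, which proves the claim.

In the situation of (T2), a nonzero map $H^b(\Phi G)\to M$ extends to $\Phi G\to M[-b]$, and its composite with $M[-b]\to\Phi G[-b]$ is nonzero on $H^b$. The claim excludes this. Condition (T1) holds because $\omega$ is trivial near $Z$. So all shifts of $G$ and $G^\vee$ are tight for both systems.

Let $\mathcal N$ come from the first system, and suppose $\operatorname{Hom}^i(\mathcal N,G)=0$ for $i\notin[a,b]$, with $b\ge2$. If $a\le0$, then $G\in\mathcal D^{[a,b-2]}$, and Proposition 2.7 raises $a$ by one without raising $b$. So we reach $a=1$. By Serre duality, the range for $G^\vee[1]$ and the second system is then $[3-b,2]$. The same argument applies to it. We obtain $\Phi\in B_Z$ with
$$\operatorname{Hom}^i(\mathcal N,\Phi G)=0\qquad(i\ne1,2).$$

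In case (2), $\Phi E$ lies in the first heart and has no nonzero subobject supported on $Z$. So it is a sheaf.

In case (1), a local equation of $\Gamma$ acts nilpotently on $\operatorname{Hom}^i(\Phi^{-1}\mathcal O_p,E)$ for $p\in Z$. If this space is nonzero, so are $\operatorname{Hom}^{i-1}(\mathcal O_p,\Phi G)$ and $\operatorname{Hom}^i(\mathcal O_p,\Phi G)$. Hence $i=2$, and $\Phi E$ is locally free at $p$. ∎

### 2.4 An auxiliary object on an affine component

In Subsections 2.4–2.6, $Z$ is an affine component with cycle $F$. We assume that either $F=Y$, or $Z\cap Y=\emptyset$ and $E$ is good along $Y$. We attach to $E$ a finite direct sum $G=\bigoplus G_u\in D_Z$ of cones of maps $E\otimes\omega^j\to E$.

If $F=Y$, take $j=1$ and the single cone $G=E\otimes\mathcal O_Y$ of $s$.

If $Z\cap Y=\emptyset$, a power of $\omega|_Y$ is trivial. Let $j>0$ be minimal with $W\otimes\omega^j\cong W$, where $W=E|_Y$. For $r=0$ we have $j=1$, since $\omega$ is trivial near $\operatorname{Supp}W$. For $r>0$, Lemma 2.3 and Riemann–Roch give $\operatorname{RHom}_Y(W\otimes\omega^i,W)=0$ for $0<i<j$. Restriction to $Y$, (2.1) and Serre duality yield
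$$\operatorname{Hom}^{<0}(E\otimes\omega^j,E)=0,\quad \operatorname{Hom}(E\otimes\omega^j,E)=ks^j\oplus kg,\quad \operatorname{RHom}(E,E\otimes\omega^j)=k[-2],$$
where $g|_Y$ is an isomorphism. For $u\in k$, let $G_u$ be the cone of $g-us^j$. The long exact sequences give
$$\operatorname{Hom}^{<0}(G_u,G_v)=0,\qquad\dim\operatorname{Hom}(G_u,G_v)=\delta_{uv}.\tag{2.6}$$

The support of $G_u$ is connected and misses $Y$, so it lies in $Z$ or misses $Z$. It lies in $Z$ exactly when $u$ is an eigenvalue of $g/s^j$ on $\operatorname{Hom}^*(A,E)$, where $A$ is a generator of $D_Z$. Let $G$ be the sum over these finitely many $u$.

An element of $B_Z$ commutes with $\otimes\omega$. Its induced action on $H^0(\omega^{-1})$ is trivial, since it is the identity outside $Z$. So $\Phi G$ is the object attached to $\Phi E$. Likewise $G^\vee$ is, up to shift, the object attached to $E^\vee\otimes\omega^{-j}$.

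**Lemma 2.9.**

1. *If $p\in Z$ and $\operatorname{Hom}^i(\mathcal O_p,E)\ne0$, then $\operatorname{Hom}^{i-1}(\mathcal O_p,G)\neq0$ and $\operatorname{Hom}^i(\mathcal O_p,G)\neq0$.*
2. *$\mathcal H^0(G_u)\ne0$ for each summand $G_u$.*
3. *Take an $\omega$-invariant heart of $D_Z$ with $H^{<0}(G)=0$, a subobject $M\subset H^0(G)$, and $b\ge0$. Suppose that the $H^i(G)$ with $i>b$ lie in an $\omega$-invariant Serre subcategory orthogonal to $M$. Then $\operatorname{Hom}(H^b(G),M)=0$, unless $b=0$ and some $G_u$ is a direct summand of $M$.*

*Proof.* (1) If $F=Y$, then $s$ acts as zero on $\operatorname{Hom}^i(\mathcal O_p,E)$. Otherwise take an eigenvalue $u$ of $g/s^j$ on this space.

(2) Otherwise $\mathcal H^0(E)\otimes\omega^j\to\mathcal H^0(E)$ is surjective. The support of $\mathcal H^0(E)$ contains a $(-1)$-curve. Restricting to it and dividing by torsion gives a surjection between bundles of equal rank and different degrees, which is impossible.

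(3) A nonzero map $H^b(G)\to M$ extends to $y\colon G\to M[-b]$. Let $x\colon M\to G$ be the natural map. The composite $xy$ is nonzero on $H^b$, so (2.6) settles the case $Z\cap Y=\emptyset$.

Let $F=Y$, and let $q\colon E\to G$ be the natural map. By (2.1), $\operatorname{Hom}^{\le0}(E,G)=kq$. Since $\operatorname{Cone}(q)=E\otimes\omega[1]$ has no summand in $D_Z$, the object $G$ is indecomposable. If $xyq\ne0$, then $b=0$ and $xy$ is not nilpotent. So $xy$ is invertible, and $G$ is a summand of $M$.

Suppose $xyq=0$. Any map from $E\otimes\omega^i$ to an object of $D_Z^{>b}$ is killed by some $s^l$. It therefore factors through $\tau_{>b}(E\otimes\omega^i\otimes\mathcal O_{lY})$. This object is orthogonal to $M$, because $E\otimes\mathcal O_{lY}$ is filtered by twists of $G$ by powers of $\omega$.

Now $yq$ factors through $\operatorname{Cone}(x)[-b-1]\in D_Z^{>b}$, so $yq=0$. Then $y$ comes from a map $E\otimes\omega\to M[-b-1]$, which vanishes for the same reason. This contradicts $y\ne0$. ∎

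### 2.5 Stability conditions on an affine component

We use the stability conditions familiar from K3 surfaces [Br2] and Kodaira curves [Ka]. A class in $K_0(D_Z)$ is determined by its Euler characteristic $\chi$ and its cycle $c$, an integral combination of the curves in $Z$. Call the class *imaginary* if $c\in\mathbb ZF$. The summands $G_u$ all have the same imaginary class. It has $c>0$ if $r>0$, and it has $c=0$ and $\chi>0$ if $r=0$.

Let $\beta,\eta$ be rational linear forms on cycles, with $\eta(F)>0$. Put
$$\theta=\chi-\beta(c),\qquad\zeta=-\theta+i\eta(c).$$
We always take $\beta$ *generic*, meaning that $\theta(v)\ne0$ whenever $\chi(v,v)=2$. Such $\beta$ are dense.

Let $\mathcal T_\beta$ consist of the sheaves in $D_Z$ whose nonzero quotients have $\theta>0$, and $\mathcal F_\beta$ of those whose subsheaves have $\theta\le0$. Put $\mathcal B_\beta=\langle\mathcal F_\beta[1],\mathcal T_\beta\rangle$.

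If $\eta$ is positive on all curves, $\zeta$ defines slope stability on sheaves, and $\mathcal B_\beta$ is the heart $\mathcal P(\frac12,\frac32]$. It is noetherian because $\zeta$ has discrete image [AP, Proposition 5.0.1]. Stable objects have $\chi(v,v)\le2$. So by genericity, a nonzero object of $\mathcal B_\beta$ with $\theta=0$ has $c\in\mathbb Z_{<0}F$.

Hence $\zeta$ defines a stability condition $\sigma_{\beta,\eta}$ with $\mathcal P(\frac12,\frac32]=\mathcal B_\beta$ for every $\eta$ with $\eta(F)>0$. Harder–Narasimhan filtrations exist since the heart is noetherian and $\theta$ is discrete [BM, Proposition B.2]. The slicing is $\omega$-invariant, and each $\mathcal P(\phi)$ has finite length. We call $\sigma_{\beta,\eta}$ *standard* if $\eta(C)\ge0$ for all curves $C\subset Z$.

**Lemma 2.10.**

1. *Some element of $B_Z$ transforms $\sigma_{\beta,\eta}$ into a standard stability condition.*
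2. *For a standard stability condition, sheaves lie in $\mathcal P[0,1]$ and points lie in $\mathcal P(1)$. Stable objects are shifts of sheaves, and no object of $\mathcal P(1)$ has support $Z$.*

*Proof.* (1) Given $C$, choose $S=\mathcal O_C(a)$ with $0<\theta(S)<1$. For $p\in C$, the object $T_S\mathcal O_p$ is an extension of $S$ by $\mathcal O_C(a-1)[1]$. So $T_S\mathcal O_p\in\mathcal B_\beta$ for all $p\in Z$.

For $A\in\mathcal B_\beta$, the cohomology sheaves of $T_S^{-1}A$ lie in degrees $[-1,1]$. The one in degree $1$ vanishes, because $\operatorname{Hom}(A,T_S\mathcal O_p[-1])=0$. So $T_S^{-1}\mathcal B_\beta$ is a tilt of the category of sheaves.

The form $\theta\circ T_S$ equals $\chi-\beta'(c)$ with $\beta'$ generic. It is nonnegative on this tilt, and vanishes only on objects with $c\in\mathbb Z_{<0}F$. So the tilt is $\mathcal B_{\beta'}$, and $T_S^{-1}$ replaces $\eta$ by its reflection in $C$. As $\eta(F)>0$, finitely many such reflections make $\eta$ dominant.

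(2) In $\mathcal B_\beta$, subobjects of objects of $\mathcal T_\beta$ are sheaves, and quotients of objects of $\mathcal F_\beta[1]$ are shifted sheaves. Hence $\mathcal T_\beta\subset\mathcal P(\frac12,1]$ and $\mathcal F_\beta[1]\subset\mathcal P[1,\frac32]$. This gives the first sentence, and shows that $\mathcal P(0,1)$ consists of sheaves. For $A\in\mathcal P(1)$, both $\mathcal H^{-1}(A)[1]$ and $\mathcal H^0(A)$ lie in $\mathcal P(1)$. Their cycles involve only curves with $\eta(C)=0$. ∎

Duality transforms $\mathcal P$ into the slicing $\mathcal P^\vee(\phi)=\mathcal P(2-\phi)^\vee[2]$, in which points still have phase $1$.

The next lemma is the analogue, for $Z$, of the fact that semistable bundles of increasing slopes on an elliptic curve admit nonzero maps.

**Lemma 2.11.** *For a standard stability condition, let $M_1\in\mathcal P(\phi)$ and $N_1\in\mathcal P(\psi)$, with $\phi-1<\psi<\phi$. Assume that one of them is invariant under $\otimes\omega$. Suppose that there are a nonzero subobject $M'\subset M_1^{\oplus l}$ in $\mathcal P(\phi)$ and a nonzero quotient $N'$ of $N_1^{\oplus l}$ in $\mathcal P(\psi)$, both of imaginary class. Then $\operatorname{Hom}(N_1,M_1)\ne0$.*

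*Proof.* We treat the case where $M_1$ is invariant. The other case is the same argument for $\mathcal P^\vee$. Put $\mathcal A=\mathcal P(\phi-1,\phi]$, and let $\mathcal S$ be the finite set of stable factors of the objects $M'\otimes\omega^i$. This is a system without Dynkin components, since $M'$ is imaginary.

Suppose $\operatorname{Hom}(N_1,M_1)=0$. For a subobject $A\subset M'\otimes\omega^i$, we have $\operatorname{Hom}(N',A)=\operatorname{Hom}^2(N',A)=0$ and $\chi(N',A)=0$. Hence $N'\perp\mathcal N$.

Let $\mathcal R\subset\mathcal A$ be the Serre subcategory of objects orthogonal to $\mathcal N$. By Lemma 2.6, the Serre subcategory $\mathcal R\oplus\mathcal N$ contains $\mathcal P(\phi)$. The function $\operatorname{Im}(e^{-i\pi\phi}\zeta)$ is discrete, has constant sign on $\mathcal A$, and vanishes only on $\mathcal P(\phi)$. So $\mathcal A/(\mathcal R\oplus\mathcal N)$ has finite length.

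Length in this quotient is a linear form on $K_0(D_Z)$. It vanishes on $M'$ and $N'$, and hence on all imaginary classes. For $p\in\operatorname{Supp}M'$, the shift of $\mathcal O_p$ in $\mathcal A$ therefore lies in $\mathcal R\oplus\mathcal N$. It is indecomposable and not orthogonal to $M'$, so it lies in $\mathcal N$.

Then $\phi\in\mathbb Z$ and $N'\perp\mathcal O_p$. But $\psi\notin\mathbb Z$ forces $c(N')\ne0$, so $\operatorname{Supp}N'=Z$. This is a contradiction. ∎

Let $\phi^+\ge\phi^-$ be the extreme phases of $G$.

**Lemma 2.12.** *For a standard stability condition, the Harder–Narasimhan factor of $G$ of phase $\phi^+$ is $\omega$-invariant if $\phi^+\ge1$. The factor of phase $\phi^-$ is $\omega$-invariant if $\phi^-\le0$.*

*Proof.* If $Z\cap Y=\emptyset$, or if the phase is an integer, then $\omega$ is trivial near the support of the factor. So let $F=Y$.

Suppose $\phi^+>1$. Take the triangle $T\to E\to E'$ in which $T$ has cohomology $\mathcal H^i(E)$ for $i<0$, $\Gamma_\Delta\mathcal H^0(E)$ for $i=0$, and zero for $i>0$. By Lemma 2.1, $T$ is rigid and $\omega$-invariant. The complex $E'\otimes\mathcal O_Y$ has no negative cohomology sheaves, so its phases are at most $1$. Hence $G$ and $T\otimes\mathcal O_Y$ have the same factors of phase greater than $1$.

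If $\phi^-<0$, use the rigid object $\tau_{>0}E$ in the same way. The phases of $(\tau_{\le0}E)\otimes\mathcal O_Y$ are nonnegative. ∎

### 2.6 Twisting along an affine component

**Proposition 2.13.** *There is $\Phi\in B_Z$ such that $\Phi E$ is good along $Z$.*

*Proof.* If $G=0$, then $\operatorname{Supp}E$ misses $Z$ and we are done. Otherwise we claim that, after twisting, there is a standard stability condition for which $G$ is semistable or lies in $\mathcal P(0,1)$.

Suppose not. Let $n\ge0$ be minimal such that $\phi^+-\phi^-<n+1$ for some twist of $G$ and some standard stability condition.

*Step 1: choice of a heart.* In Steps 1 and 2 we shift $G$ so that it lies in $\mathcal P(\psi,\psi+n+1)$ with $0<\psi<1$. By Lemma 2.10 (2), its cohomology sheaves lie in degrees $[-n-1,0]$. Moreover the quotients of $\mathcal H^0(G)$ lie in $\mathcal P(\psi,1]$, and the subsheaves of $\mathcal H^{-n-1}(G)$ lie in $\mathcal P[0,\psi)$.

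So $\theta+\cot(\pi\psi)\eta(c)$ is positive on the nonzero quotients and negative on the nonzero subsheaves. Only finitely many cycles occur, and $\chi$ is bounded on the relevant side, so these conditions are open. Replace $\beta$ by a generic rational form near $\beta-\cot(\pi\psi)\eta$.

Then $G$ has $\mathcal B_\beta$-cohomology in degrees $[-n,0]$. Put $M=H^{-n}(G)$ and $N=H^0(G)$. Both are nonzero by minimality of $n$, and $\theta>0$ on all nonzero subobjects of $M$.

*Step 2: reaching $\phi^+-\phi^-\le n$.* Keep $\beta$ fixed, and let $\eta$ vary with $\eta(F)=1$. On $\mathcal B_\beta$ the phase increases with $\nu=-\eta(c)/\theta$. Let $\nu^+(M)$ be the maximal slope of a subobject of $M$, and $\nu^-(N)$ the minimal slope of a quotient of $N$. We want $\eta$ with $\nu^+(M)\le\nu^-(N)$. Suppose there is none.

Fix one $\eta_0$. A subobject of $M$, or a quotient of $N$, has boundedly many stable factors with $\theta>0$. Each of these has $c^2\ge-2$, and the remaining factors are imaginary. So only finitely many pairs $(\theta,\,c\bmod F)$ occur.

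Consequently $\nu^+(M)-\nu^-(N)$ is the maximum of finitely many rational affine functions of $\eta$. It attains a positive minimum at a rational point. At that point, let $M_1\subset M$ be the factor of maximal slope, and $N_1$ the factor of $N$ of minimal slope.

At a minimum, zero is a convex combination of the gradients of the active functions. The gradient of $\nu(A)$ is $-c(A)/\theta(A)$ modulo $F$. Clearing denominators and taking direct sums, we obtain a nonzero subobject $M'\subset M_1^{\oplus l}$ and a nonzero quotient $N'$ of $N_1^{\oplus l}$, of the respective extreme slopes, with
$$c(M')\equiv c(N')\pmod{\mathbb QF}.$$

Lemma 2.9 (3) gives $\operatorname{Hom}(N_1,M_1)=0$. Its exception does not occur for $n=0$, because each $G_u$ then has slope $\nu(G)<\nu^+(M)$. Also $\operatorname{Hom}^2(N',M')=0$, by comparison of slopes. Therefore
$$0\le-c(M')^2=\chi(N',M')\le0,$$
and both $M'$ and $N'$ are imaginary.

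Make the stability condition standard by Lemma 2.10, and undo the shift of $G$. By assumption $G\notin\mathcal P(0,1)$, so $M_1$ or $N_1$ is $\omega$-invariant by Lemma 2.12. This contradicts Lemma 2.11.

So the required $\eta$ exists. By Lemma 2.10 and the minimality of $n$, we may assume $\phi^+-\phi^-=n$ for a standard stability condition. Here $n\ge1$, since $G$ is not semistable.

*Step 3: strict decrease.* Suppose first that $\phi=\phi^+>1$. Put $\mathcal A=\mathcal P(\phi-1,\phi]$, and let $\mathcal S$ consist of the stable factors of $G$ of phase $\phi$. By Lemma 2.12 this is a system and (T1) holds. Its twists lie in $B_Z$, by Lemmas 2.10 and 2.4. Objects of $\mathcal P(\phi)$ have $\mathcal H^0=0$, so Lemma 2.9 (2) and (3) give (T2).

Now $G\in\mathcal D^{[0,n]}$ with $H^n(G)\in\mathcal P(\phi)$. Take $\Phi$ from Proposition 2.7. By (2.3), $H^n(\Phi G)\in\mathcal P(\phi)$. By (2.4), $H^0(\Phi G)$ has no nonzero subobject in $\mathcal P(\phi)$. So $\Phi G\in\mathcal P[\phi-n,\phi)$, against the minimality of $n$.

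If $\phi^+\le1$, then $\phi^-\le0$, and we apply the same argument to $G^\vee$ and $\mathcal P^\vee$. For (T2) we need that no $\Phi G_u$ lies in $\mathcal P(\phi^-)$. If $\phi^-<0$, this follows from $\mathcal H^0(\Phi G_u)\ne0$. If $\phi^-=0$, it follows from $\zeta(G_u)\notin\mathbb R_{>0}$. This proves the claim.

The same two facts show that a semistable $G$ has phase in $(0,1]$. If $r>0$, then $\zeta(G)\notin\mathbb R$, so $G\in\mathcal P(0,1)$ in either case. Thus $\operatorname{Hom}^i(\mathcal O_p,G)=0$ for $i\ne1,2$, and $E$ is locally free along $Z$ by Lemma 2.9 (1). If $r=0$, then $\zeta(G)\in\mathbb R$, so $G\in\mathcal P(1)$. Then $Z\not\subset\operatorname{Supp}E$, by Lemmas 2.9 (1) and 2.10 (2). ∎

### 2.7 Conclusion

*Proof of Theorem 1.3.* In case (II), apply Proposition 2.13 first to the support of $Y$. In either case $E$ is now good along $Y$. Apply the proposition to each remaining affine component.

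Suppose $r>0$, and put $V=\mathcal H^0(E)/\Gamma_\Delta\mathcal H^0(E)$. This sheaf is rigid. Its torsion subsheaf is rigid and misses $Y$, so it is supported on $\Delta$ and hence is zero. Lemma 2.1 (1), applied to the triangle $(V^{**}/V)[-1]\to V\to V^{**}$, shows that the finite length sheaf $V^{**}/V$ is rigid, hence zero. So $E$ is a vector bundle outside the negative definite components of $\Delta$. Proposition 2.8 (1) finishes the proof.

Suppose $r=0$. The union $Z$ of the $(-2)$-curves in $\operatorname{Supp}E$ is negative definite, and $E$ is a sheaf outside $Z$. Proposition 2.8 (2) makes $E$ a sheaf. Since $c_1(E)^2=-1$, Lemma 2.4 makes it a line bundle on a $(-1)$-curve. ∎

*Proof of Corollary 1.4.* Theorem 1.3 gives (1) ⇒ (2).

(2) ⇒ (3). Let $\Gamma$ be a smooth rational curve with $\Gamma^2=-n\le-3$. Mutating the exceptional pair $(\mathcal O,\mathcal O(\Gamma))$ gives an exceptional sheaf $L$ with
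$$0\to\mathcal O_\Gamma(-n)\to L\to\mathcal O^{\oplus n-1}\to0.$$
Since $K\cdot\Gamma>0$, we have $\operatorname{Hom}(L,L\otimes\omega^i)\ne0$ for all $i\gg0$. Autoequivalences preserve this property. A line bundle on a $(-1)$-curve does not have it. Neither does a vector bundle, since $K\cdot H<0$ for some ample $H$.

(3) ⇒ (1). Riemann–Roch gives $Y\in|-K|$. A curve $\Gamma$ with $K\cdot\Gamma>0$ is a component of $Y$ with $\Gamma^2<0$. If $p_a(\Gamma)>0$, then $K+\Gamma$ is effective, which forces $\Gamma=Y$ and contradicts $K^2\ge0$. So $\Gamma$ is smooth rational with $\Gamma^2\le-3$. ∎

## 3 Exceptional objects sharing classes in $K_0$

We prove Theorem 1.5. For positive rank we follow the pattern of [OU] and [IOU] on $\mathbb F_2$. We use the relation [IU, Lemma 4.15]
$$T_{\mathcal O_C(a-1)}T_{\mathcal O_C(a)}\cong-\otimes\mathcal O(C).\tag{3.1}$$

**Lemma 3.1.** *Let $V$ be an exceptional vector bundle.*

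1. *Any exceptional bundle $V'$ with $[V']=[V]$ is isomorphic to $V$.*
2. *For $\Phi\in B(X)$ there is $\Psi\in B(X)$, with the same action on $K_0(X)$, such that $\Psi V$ is a vector bundle.*

*Proof.* (1) A nonzero map $V'\to V\otimes\omega$ would be injective by Lemma 2.3, and its determinant would be a nonzero section of $\omega^r$. So $\operatorname{Ext}^2(V,V')=0$. As $\chi(V,V')=1$, there is a nonzero map $V\to V'$. It is injective with constant determinant, so it is an isomorphism.

(2) By induction we may assume $\Phi=T_{\mathcal O_C(a)}^{\pm1}$. The divisor $r(K+C)$ is not effective, so $\operatorname{Ext}^2(V,V(-C))=0$ as in (1). Hence $V|_C$ is rigid, and
$$V|_C\cong\mathcal O_C(d)^{\oplus m}\oplus\mathcal O_C(d+1)^{\oplus r-m}.$$
Then $T_{\mathcal O_C(d)}^{-1}V=\ker(V\to\mathcal O_C(d)^{\oplus m})$ is a vector bundle. By (3.1), we may take $\Psi=\mathcal O((d-a)C)\otimes T_{\mathcal O_C(d)}^{-1}$. ∎

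*Proof of Theorem 1.5.* For nonzero rank, write $E=\Phi V[m]=(\Phi\Psi^{-1})(\Psi V)[m]$. Here $\Phi\Psi^{-1}$ acts trivially on $K_0(X)$, and $\Psi V$ is the unique exceptional bundle of class $\pm[E]$.

For rank zero, write $E=\Phi_1L[m]$ and $E'=\Phi_2L'[m']$, with $L,L'$ line bundles on $(-1)$-curves $e,e'$. Twists preserve $K\cdot c_1$, so $m-m'$ is even.

The twists $T_{\mathcal O_C(-1)}$ act on $K_0(X)$ by reflecting $c_1$. By (3.1), $\Phi_2^{-1}\Phi_1$ acts as an element $w$ of the Weyl group of $\Delta$ followed by $\otimes\mathcal O(D)$, with $D$ supported on $\Delta$. We have $w(e)=e'$, and both $e$ and $e'$ are nonnegative on all $(-2)$-curves. Hence $w$ is a product of reflections in curves $C$ with $C\cdot e=0$ [Hu, Theorem 5.13].

Let $\Psi$ be the corresponding product of twists $T_{\mathcal O_C(-1)}$, followed by $\otimes\mathcal O(D)$. Then $\Psi L=L(D)\cong L'$. So $\Phi_2\Psi\Phi_1^{-1}$ acts trivially on $K_0(X)$ and sends $E$ to an even shift of $E'$. ∎

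## 4 Some results on exceptional collections

We use Krah's theorem [Kr, Theorem 1.2 (ii)]. On a surface with $\chi(\mathcal O)=1$ and numerical Grothendieck group of rank at most $12$, any two exceptional bases of that group are related by mutations and sign changes.

### 4.1 Transitivity

*Proof of Theorem 1.6 (1).* We use induction on the Picard number. If $X$ has no $(-1)$-curve, it is $\mathbb P^2$, $\mathbb F_0$ or $\mathbb F_2$, and the result is [IOU, Theorems 1.1 and 1.4].

Let $\pi\colon X\to X'$ contract a $(-1)$-curve $e$ to a point $p$. By [Or] and induction, the collections of maximal length starting with $\mathcal O_e(-1)$ are full and lie in one orbit $\mathfrak c_e$. If $e$ and $e'$ are disjoint, then $\mathfrak c_e=\mathfrak c_{e'}$.

By Krah's theorem and Theorem 1.5, every orbit is a $B(X)$-translate of $\mathfrak c_e$. So it suffices to show that $T_S$ preserves $\mathfrak c_e$ for $S=\mathcal O_C(a)$. We use induction on $m=e\cdot C$. The case $m=0$ is clear. Put $C'=\pi(C)$.

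If $m=1$, then $C'$ is a $(-1)$-curve. So $\mathfrak c_e$ contains a collection starting with $A=\mathcal O_e(-1)$ and $A'=\pi^*\mathcal O_{C'}(a)$. The sequence $0\to A\to A'\to S\to0$ shows that $T_SA=A'$, and that $T_S$ preserves $\langle A,A'\rangle$ and fixes the other members. Thus $T_S$ acts on this collection as a mutation, up to shift.

Let $m\ge2$. The curve $C'$ is nef and has multiplicity $m$ at $p$, with $C'^2=m^2-2$ and $-K_{X'}\cdot C'=m$. It suffices to find a $(-1)$-curve $e'\subset X'$ with $e'\cdot C'<m$. Such a curve misses $p$, so we may replace $e$ by its pullback. The Hodge index theorem leaves two cases.

* $K_{X'}^2=2$, $m=2$ and $C'\sim-K_{X'}$. Any $(-1)$-curve will do.
* $K_{X'}^2=1$. The class $D=C'+(m-1)K_{X'}$ has $D^2=K_{X'}\cdot D=-1$, so it is effective. Its component $e'$ of anticanonical degree one satisfies $e'\cdot C'\le D\cdot C'=m-2$. In particular $e'\not\sim-K_{X'}$, so $e'$ is a $(-1)$-curve. ∎

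### 4.2 Extending an exceptional object via deformation

*Proof of Theorem 1.6 (2).* The surfaces $\mathbb F_0$ and $\mathbb F_2$ are covered by [IOU]. So let $X$ be an iterated blow-up of $\mathbb P^2$ in $n\le9$ points. By Theorem 1.3 and [Or], we may assume that the object is a vector bundle $V$. By Krah's theorem and Theorem 1.5, it suffices to show that $[V]$ belongs to an exceptional basis.

Lift the centers of the blow-ups to general sections over a complete discrete valuation ring with residue field $k$ and fraction field of characteristic zero. Since $\operatorname{Ext}^2(V,V)=0$, the bundle lifts. It is exceptional on the geometric generic fiber, which has the same Grothendieck group and Euler form as $X$.

If $n\le8$, this fiber is a del Pezzo surface, on which every exceptional object belongs to a full exceptional collection [KO].

If $n=9$, the fiber has a smooth anticanonical curve, on which the bundle is simple by (2.1). So $r$ and $K\cdot c_1(V)$ are coprime [At]. Identify $K_0(X)$ with the Grothendieck group of a complex rational elliptic surface with a section and irreducible fibers. Its Fourier–Mukai autoequivalences realize all of $SL_2(\mathbb Z)$ on rank and fiber degree [Br1].

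One of them sends $[V]$ to a class of rank zero whose first Chern class $D$ satisfies $D^2=K\cdot D=-1$. Such a $D$ is effective, and it is a section because the fibers are irreducible. The class is therefore that of a line bundle on a $(-1)$-curve, which belongs to a full exceptional collection. ∎
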